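\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf Orbital stability and soliton resolution in the cubic
defocusing NLS equation with nonzero boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the black soliton of the one-dimensional cubic defocusing
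NLS equation, like every dark soliton, is orbitally stable with a
linear bound in the $H^s$ energy space for every $s\ge0$. We then
consider arbitrary data in the largest of these spaces, with no
smallness, decay rate or spectral assumption, and prove soliton
resolution in the uniformly local topology: each eigenvalue in the gap
of the Lax operator produces one soliton, and everywhere else the
solution becomes locally constant. If the energy is finite, the
solitons carry all the energy that remains in a subsonic cone.
\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper takes the orbital stability theorem of Gallay and Pelinovsky
\cite{GP} for the black soliton as its starting point, and removes first
its restriction on the regularity and then the assumption that the
solution is close to a soliton. We write the cubic defocusing NLS
equation in the Gross--Pitaevskii form
\begin{equation}\label{nls}
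  iq_t+q_{xx}+2(1-|q|^2)q\,=\,0,\qquad (x,t)\in\R\times\R .
\end{equation}
The substitution $q(x,t)=e^{2it}\Psi(\sqrt2x,2t)$ leads to the equation
$i\Psi_t+\Psi_{xx}-|\Psi|^2\Psi=0$ used in \cite{GP}. The dark solitons
are the solutions $Q_\lambda(x+2\lambda t)$, where
\begin{equation}\label{soliton}
  Q_\lambda(x)\,=\,\kappa\tanh(\kappa x)-i\lambda,\qquad
  \kappa=\sqrt{1-\lambda^2},\qquad -1<\lambda<1 ,
\end{equation}
and $Q_0$ is the black soliton. Their speeds are smaller than the speed
of sound, which is $2$. For $s\ge0$ we work in the space
\[
  X^s\,=\,\bigl\{q\in H^s_\loc(\R)\,:\ q_x\in H^{s-1}(\R),\
  |q|^2-1\in H^{s-1}(\R)\bigr\},
\]
with the distance
\[
  d_s(p,q)\,=\,\|p_x-q_x\|_{H^{s-1}}+\bigl\||p|^2-|q|^2\bigr\|_{H^{s-1}}
  +\|p-q\|_{L^2(-1,1)} .
\]
We denote by $E^s(q)$ the norm of $(q_x,|q|^2-1)$ in
$H^{s-1}\times H^{s-1}$. Thus $E^1(q)^2$ is the energy and $X^1$ is the
energy space. Koch and Liao \cite{KL1,KL2} proved that \eqref{nls} is
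globally well-posed in $X^s$ for all $s\ge0$.

Orbital stability in $X^1$ is due to Lin \cite{Lin} for $\lambda\ne0$
and to B\'ethuel, Gravejat, Saut and Smets \cite{BGSS} for $\lambda=0$;
see also \cite{GZ} for localized perturbations and \cite{BGSc} for
chains of well-separated solitons. The result of \cite{GP} concerns the
black soliton in $X^2$, and rests on a higher-order conserved quantity.
Asymptotic stability under small perturbations in $X^1$, in a weak
topology, was proved in \cite{BGS} for $\lambda\ne0$ and in \cite{GS}
for $\lambda=0$; see also \cite{KM}. For $\lambda\neq0$, Holmer and
Malik \cite{HM} recently obtained strong convergence in the local energy
norm. For large data, Cuccagna and Jenkins \cite{CJ} described the
solution in subsonic cones by inverse scattering, which requires smooth
data in weighted spaces. We are not aware of a stability result below
the energy space, or of a resolution theorem for general data of finite
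energy.

Our approach uses the Zakharov--Shabat system \cite{ZS}
\begin{equation}\label{ZS}
  \psi_x\,=\,U\psi,\qquad
  U=\begin{pmatrix}-i\lambda&q\\ \bar q&i\lambda\end{pmatrix},
\end{equation}
which is the eigenvalue equation $L_q\psi=\lambda\psi$ for a
self-adjoint Dirac operator $L_q$. If $q\in X^0$, the essential spectrum
of $L_q$ is $\Sigma=\R\setminus(-1,1)$. By an \emph{eigenvalue} we always
mean an eigenvalue in the gap $(-1,1)$. These are simple, can accumulate
only at $\pm1$, and are conserved by the flow. Given an eigenfunction
$\psi=(\psi_1,\psi_2)$, we set
\begin{equation}\label{darboux}
  \tilde q(x)\,=\,q(x)+\frac{\psi_1(x)\overline{\psi_2(x)}}
  {\int_x^\infty|\psi_1(y)|^2\dd y}\,.
\end{equation}
This is the double commutation, or Darboux, transformation, see
\cite{Te}. It sends $Q_\lambda$ to a constant. Our first observation is
that it measures the distance to the orbit of a soliton, at every level
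of regularity.

\begin{proposition}\label{prop-main}
Fix $s\ge0$ and $\mu\in(-1,1)$, and let
$\DD(q)=\inf_{\alpha,\xi\in\R}d_s(e^{-i\alpha}q(\cdot+\xi),Q_\mu)$. There
exist $\epsilon_0,C>0$ such that, if $q\in X^s$ and $\DD(q)<\epsilon_0$,
then $L_q$ has exactly one eigenvalue $\lambda$ in a fixed neighborhood
of $\mu$, and the associated function \eqref{darboux} satisfies
\begin{equation}\label{coercive}
  C^{-1}\DD(q)\,\le\,|\lambda-\mu|+E^s(\tilde q)\,\le\,C\,\DD(q).
\end{equation}
\end{proposition}

Since $\tilde q$ is again a solution of \eqref{nls}, this leads to the
following statement.

\begin{theorem}\label{thm-orbital}
Fix $s\ge0$ and $\mu\in(-1,1)$. There exist $\delta_0,C>0$ such that, if
$q_0\in X^s$ and $\delta:=d_s(q_0,Q_\mu)\le\delta_0$, the solution of
\eqref{nls} with initial data $q_0$ satisfies
\begin{equation}\label{orbital}
  d_s\bigl(e^{-i\alpha(t)}q(\cdot+\xi(t),t),Q_\mu\bigr)
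  +|\dot\xi(t)+2\mu|+|\dot\alpha(t)|\,\le\,C\delta,\qquad t\in\R,
\end{equation}
for some functions $\xi,\alpha\in C^1(\R)$.
\end{theorem}

Our main result describes the long-time behavior of all solutions. We
denote by $(\lambda_j)$ the eigenvalues of $L_{q_0}$, which form a finite
or countable family, possibly empty. They are ordered so that the
numbers $\kappa_j=(1-\lambda_j^2)^{1/2}$ do not increase.

\begin{theorem}\label{thm-resolution}
Let $0\le s\le1$, and let $q$ be the solution of \eqref{nls} with
arbitrary initial data $q_0\in X^s$. There exist functions
$\xi_j,\alpha_j\in C^1(\R)$ with the following properties.\\[1mm]
{\bf a)} For every $j$, as $t\to+\infty$,
\[
  e^{-i\alpha_j(t)}q(\cdot+\xi_j(t),t)\to Q_{\lambda_j}\ \hbox{ in }
  H^s_\loc(\R),\qquad\dot\xi_j(t)\to-2\lambda_j,\qquad\dot\alpha_j(t)\to0 .
\]
{\bf b)} If $t_n\to+\infty$ and $|x_n-\xi_j(t_n)|\to\infty$ for every
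$j$, there exist unimodular constants $\omega_n$ such that
$\omega_nq(\cdot+x_n,t_n)\to1$ in $H^s_\loc(\R)$.
\end{theorem}

No restriction is placed on the size of $x_n$, so the description is
uniform on the whole line. In the energy space we can say more.

\begin{theorem}\label{thm-energy}
Let $q_0\in X^1$, and set $\kappa_j=0$ if there are fewer than $j$
eigenvalues. Then, for every $N\ge0$,
\begin{equation}\label{uniform}
  \lim_{t\to+\infty}\Bigl\|1-|q(\cdot,t)|^2-\sum_{j\le N}\kappa_j^2
  \sech^2\bigl(\kappa_j(\cdot-\xi_j(t))\bigr)\Bigr\|_{L^\infty(\R)}
  \,=\,\kappa_{N+1}^2 .
\end{equation}
Moreover, if $0<c<2$ and
$\Omega_{c,R}(t)=\{|x|\le ct:\ |x-\xi_j(t)|\ge R\hbox{ for all }j\}$, then
\begin{equation}\label{cone}
  \lim_{R\to\infty}\ \limsup_{t\to+\infty}\int_{\Omega_{c,R}(t)}
  \Bigl(|q_x|^2+(1-|q|^2)^2\Bigr)\dd x\,=\,0 .
\end{equation}
\end{theorem}

\begin{remark}
Near $Q_0$, the distance $d_2$ is equivalent after rescaling to the one
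used in \cite{GP}, see Lemma~4.2 there. So the case $s=2$, $\mu=0$ of
Theorem~\ref{thm-orbital} contains the main theorem of that paper. The
functions $\xi,\alpha$ in \eqref{orbital} are those that
Theorem~\ref{thm-resolution} attaches to the eigenvalue
$\lambda=\mu+\mathcal O(\delta)$. Together, the two theorems give the
asymptotic stability of the black and dark solitons in $X^0$, with
strong local convergence.
\end{remark}

\begin{remark}
The idea of proving stability by removing the soliton with a Miura or
B\"acklund map is taken from \cite{MV,MP,BK}. The proof of
Theorem~\ref{thm-resolution} consists in showing that all limit profiles
are \emph{reflectionless}. For spatial shifts of Jacobi matrices, this is
a theorem of Remling \cite{Re1}. Kotani \cite{Ko} obtained a version for
the KdV flow on a special class of data, and the question for Toda type
flows is raised in \cite{Re2}. Our argument relies on a Szeg\H{o}
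condition, proved by the method of \cite{DK,Ki}, and on a normalization
of the Weyl solutions by outer functions, in the spirit of \cite{VY}. It
needs no information on the singular spectrum in $\Sigma$. The closest
statement we know is the dichotomy of Badreddine, Killip and Vi\c{s}an
\cite{BKV} for $L^2$ solutions of the Benjamin--Ono equation along rays.
Like \cite{GGM}, it uses an explicit formula for that equation.
\end{remark}

The paper proceeds as follows. Section~\ref{sec:lax} recalls the Cauchy
theory and constructs the Lax pair for rough solutions. In
Section~\ref{sec:modulation} we study the solutions of \eqref{ZS} in the
gap and define the modulation parameters. Orbital stability is proved in
Section~\ref{sec:stability}. Section~\ref{sec:reflectionless} establishes
the reflectionless property, from which we deduce
Theorems~\ref{thm-resolution} and \ref{thm-energy} in
Section~\ref{sec:resolution}.

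\section{The Cauchy problem and the Lax pair}
\label{sec:lax}

Throughout, $\varrho\in C_c^\infty(-1,1)$ is nonnegative with integral
one, and $\varrho_\ell=\ell^{-1}\varrho(\cdot/\ell)$. For $\tau\ge2$, let
\[
  E^s_\tau(q)^2\,=\,\int_\R(\tau^2+\nu^2)^{s-1}\Bigl(|\widehat{q_x}(\nu)|^2
  +|\widehat{|q|^2-1}(\nu)|^2\Bigr)\dd\nu ,
\]
and normalize the Sobolev norms so that $E^s=E^s_2$. We use the following
results of Koch and Liao.

\begin{theorem}[\cite{KL1,KL2}]\label{thm-KL}
Let $s\ge0$. For $q_0\in X^s$, equation \eqref{nls} has a global
solution, unique in a Strichartz class, with $q-q_0\in C(\R,H^s)$. If
$q_0^n-q_0\to0$ in $H^s$, then $q^n-q\to0$ in $H^s$, locally uniformly in
time. Moreover, there exist $C>0$ and conserved functionals
$\mathcal E^s_\tau$, $\tau\ge2$, such that
\begin{equation}\label{KL}
  |\mathcal E^s_\tau(q)-E^s_\tau(q)^2|\,\le\,C\tau^{-1/2}E^0_\tau(q)\,
  E^s_\tau(q)^2\qquad\hbox{if}\quad C\tau^{-1/2}E^0_\tau(q)<\tfrac12 .
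\end{equation}
\end{theorem}

The assertions about differences in $H^s$ come from the fixed point
argument of \cite[Section~2]{KL1}. By a continuity argument, \eqref{KL}
yields
\begin{equation}\label{apriori}
  \sup_{t\in\R}E^s_\tau(q(t))\,\le\,2E^s_\tau(q_0),\qquad\tau\ge\tau_0,
\end{equation}
where $\tau_0$ depends only on $s$ and on a bound for $E^0(q_0)$. We call
a solution \emph{smooth} if $q_0\in X^k$ for all $k$. Mollifying the data,
we can approximate any solution by smooth ones as in
Theorem~\ref{thm-KL}.

The next lemma is close to the description of $X^0$ given in \cite{KL1}.

\begin{lemma}\label{lem-phase}
Any $q\in X^0$ can be written as $q=e^{i\varphi}(1+\beta)$, where $\varphi$
is real and $\|\varphi_x\|_{L^2}+\|\beta\|_{L^2}\le C$. The constant depends
only on a bound for $E^0(q)$.
\end{lemma}

\begin{proof}
Let $p=\varrho*q$. Then $\|q-p\|_{L^2}+\|p_x\|_{H^1}\le C$ and
$|p|^2\le\varrho*|q|^2\le C$. The function
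\begin{equation}\label{modulus}
  |p|^2-1\,=\,(|q|^2-1)-2\Re\bigl(\bar p(q-p)\bigr)-|q-p|^2
\end{equation}
is bounded in $H^{-1}$ and its derivative is bounded in $L^2$, so it is
bounded in $H^1$. Hence $\{|p|\le1/2\}$ is covered by a bounded number of
unit intervals. Outside their union we let $\varphi$ be an argument of
$p$. Across each component of the union we interpolate linearly, choosing
the branches so that the increment is at most $\pi$ in absolute value.
Then $\varphi_x$ and $p-e^{i\varphi}$ are bounded in $L^2$.
\end{proof}

The use of \eqref{KL} to control high frequencies at $s=1$, as in the
following lemma, appears in \cite{HM}.

\begin{lemma}\label{lem-compact}
Let $0\le s\le1$ and $q_0\in X^s$. Then
\begin{equation}\label{tight}
  \lim_{\tau\to\infty}\ \sup_{t\in\R}\int_{|\nu|\ge\tau}|\nu|^{2s-2}
  |\widehat{q_x}(\nu,t)|^2\dd\nu\,=\,0 .
\end{equation}
The family $\{q(\cdot+y,t)\}_{y,t\in\R}$ is relatively compact in
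$H^s_\loc(\R)$, and its limit points lie in $X^s$.
\end{lemma}

\begin{proof}
If $s<1$, then $E^s_\tau(q_0)\to0$ as $\tau\to\infty$, and \eqref{tight}
follows from \eqref{apriori}. If $s=1$, the quantity
\[
  E^1(q)^2-\tau^2E^0_\tau(q)^2\,=\,\int_\R\frac{\nu^2}{\tau^2+\nu^2}
  \Bigl(|\widehat{q_x}|^2+|\widehat{|q|^2-1}|^2\Bigr)\dd\nu
\]
is conserved up to $\mathcal O(\tau^{-3/2})$, by \eqref{KL} and the bound
$E^0_\tau\le\tau^{-1}E^1$. At $t=0$ it tends to zero as $\tau\to\infty$,
which gives \eqref{tight}. Compactness follows from \eqref{tight},
\eqref{apriori} and Lemma~\ref{lem-phase}, and the last claim from weak
lower semicontinuity.
\end{proof}

We now collect some standard facts of Weyl theory, see \cite{We}. Let
$q\in X^0$. By Lemma~\ref{lem-phase}, conjugation with
${\rm diag}(e^{i\varphi/2},e^{-i\varphi/2})$ turns $L_q$ into
$L_1+\mathcal V$, where $L_1$ corresponds to $q\equiv1$ and
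$\|\mathcal V\|_{L^2}\le C$. So the essential spectrum is $\Sigma$. For
$\lambda\in\C\setminus\Sigma$, system \eqref{ZS} has solutions $\psi_\pm$,
unique up to a factor, that are square integrable near $\pm\infty$. We set
\[
  f_+(\lambda;x)=\frac{\psi_{+,1}(x)}{\psi_{+,2}(x)},\qquad
  f_-(\lambda;x)=\frac{\psi_{-,2}(x)}{\psi_{-,1}(x)},\qquad
  G=\frac{1+f_+f_-}{1-f_+f_-}\,.
\]
These functions are analytic in the upper half-plane $\C_+$. The identity
$\partial_x(|\psi_1|^2-|\psi_2|^2)=2\Im\lambda\,|\psi|^2$ shows that
$|f_\pm|<1$ there. It also shows that a solution with $|\psi_1|\le|\psi_2|$
on $\R_+$ is a multiple of $\psi_+$, and similarly on $\R_-$. Hence
$f_\pm$ depend continuously on $q\in L^2_\loc$, locally uniformly in
$\C_+$. They extend analytically across $(-1,1)$ with $|f_\pm|=1$, and the
eigenvalues are the points of $(-1,1)$ where $f_+f_-=1$. On $\Sigma$,
$f_\pm$ denote the nontangential boundary values. The Herglotz function
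$iG$ is the trace of the Green matrix at $(x,x)$, and on $(-1,1)$ its
representing measure is
\begin{equation}\label{measure}
  \sum_j\frac{|\psi^{(j)}(x)|^2}{\|\psi^{(j)}\|_{L^2}^2}\,\delta_{\lambda_j},
\end{equation}
where $\psi^{(j)}$ are the eigenfunctions. Finally, $f=f_+$ solves
\begin{equation}\label{riccati}
  f_x\,=\,q-2i\lambda f-\bar qf^2 .
\end{equation}

Equation \eqref{nls} is the compatibility condition for \eqref{ZS} and
\begin{equation}\label{ZSt}
  \psi_t\,=\,V\psi,\qquad V=2\lambda U+
  i\begin{pmatrix}1-|q|^2&q_x\\-\bar q_x&|q|^2-1\end{pmatrix}.
\end{equation}
For a smooth solution, let $T(\lambda;x,t)$ be the fundamental matrix of
\eqref{ZS}, \eqref{ZSt} with $T(\lambda;0,0)={\rm Id}$. It is entire in
$\lambda$ and $\det T=1$. For real $\lambda$, it preserves
$|\psi_1|^2-|\psi_2|^2$ and commutes with the involution
$\psi^\dagger=(\bar\psi_2,\bar\psi_1)$.

\begin{lemma}\label{lem-transfer}
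Let $q_0\in X^0$. The matrices $T$ of the smooth approximations of $q$
converge locally uniformly in $(\lambda,x,t)$. The limit $T$ has the
properties just listed, solves \eqref{ZS} for each $t$, and satisfies
\begin{equation}\label{Tbound}
  |T(\lambda;x,t)T(\lambda;x',t')^{-1}|\,\le\,e^{C(1+|x-x'|+|t-t'|)},
\end{equation}
uniformly for $\lambda$ in compact sets.
\end{lemma}

\begin{proof}
The approximations are bounded in $L^2(y,y+1)$, uniformly in $y$ and $t$.
So the propagator $S(x,t)=T(x,t)T(0,t)^{-1}$ of \eqref{ZS} is bounded by
$e^{C(1+|x|)}$ and is uniformly H\"older continuous near $x=0$. It depends
continuously on $q(t)\in L^2_\loc$. Fix $\ell$ so small that
$\bar S=\int\varrho_\ell S\dd x$ is within $1/2$ of the identity. Then
$\bar T(t)=\bar S(t)T(0,t)=\int\varrho_\ell T\dd x$ solves
\[
  \bar T'\,=\,\Bigl(\int_\R\varrho_\ell VS\dd x\Bigr)\bar S^{-1}\,\bar T .
\]
We integrate by parts the terms containing $q_x$ and use $S_x=US$. The
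coefficient is then seen to be uniformly bounded, and to be a continuous
function of $q(t)\in L^2(-1,1)$. This gives the convergence, and
\eqref{Tbound} for $x=x'=0$. The same argument applies at any base point,
and \eqref{Tbound} follows.
\end{proof}

From now on, solutions of \eqref{ZS} are extended in time by
$\psi(x,t)=T(\lambda;x,t)\psi(0,0)$. By \eqref{Tbound} with $x=x'$, square
integrability near $\pm\infty$ is preserved. In particular, the
eigenvalues do not depend on time.

\section{Real solutions and modulation parameters}
\label{sec:modulation}

In this section $\lambda\in(-1,1)$ and $\kappa=\sqrt{1-\lambda^2}$. We call
a nonzero solution \emph{real} if $\psi=\psi^\dagger$. By uniqueness,
$\psi_\pm$ can be chosen real. A real solution has the form
$\psi=r(e^{i\theta/2},e^{-i\theta/2})$ with $r>0$, and \eqref{ZS} becomes
\begin{equation}\label{miura}
  q\,=\,e^{i\theta}\bigl(w+i(\lambda+a)\bigr),\qquad\hbox{where}\quad
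  w=\frac{r_x}{r},\quad a=\frac{\theta_x}{2}\,.
\end{equation}
This representation remains regular at the zeros of $q$. For the
eigenfunction of $Q_\lambda$ we have $\theta=\pi$, $r=\sech(\kappa x)$,
$a=0$ and $w=W$, where
\[
  W(x)\,=\,-\kappa\tanh(\kappa x),\qquad W_x-W^2+\kappa^2=0 .
\]
Equation \eqref{ZSt} becomes
\begin{equation}\label{system}
  \partial_t\log r\,=\,2\lambda w-a_x-2aw,\qquad
  \tfrac12\theta_t\,=\,w_x-w^2+\kappa^2-2\lambda a-3a^2,
\end{equation}
and the first equation can be written as
\begin{equation}\label{continuity}
  \partial_t(r^2)+\partial_x\bigl(2(a-\lambda)r^2\bigr)\,=\,0 .
\end{equation}
Conversely, if smooth functions $r>0$ and $\theta$ solve \eqref{system},
substitution shows that \eqref{miura} solves \eqref{nls}. For solutions in
$X^0$, Lemma~\ref{lem-transfer} and \eqref{miura} show that the functions
$a,w$ of the smooth approximations converge in $L^2_\loc$, locally
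uniformly in time. So \eqref{system} and \eqref{continuity} hold in the
sense of distributions.

\begin{lemma}\label{lem-real}
Let $q_0\in X^0$ and let $\psi$ be a real solution.\\[1mm]
{\bf a)} One has $\sup_t\|a(t)\|_{L^2}<\infty$. For each $t$ and on each
half-line, one of the functions $w\pm\kappa$ is square integrable.\\[1mm]
{\bf b)} If $\psi=\psi_+$, then, as $|x|+|t|\to\infty$,
\begin{equation}\label{growth}
  \log r(x,t)\,=\,o(|x|+|t|)-\begin{cases}\kappa\,(x+2\lambda t)&
  \hbox{if $\lambda$ is not an eigenvalue},\\
  \kappa\,|x+2\lambda t|&\hbox{if $\lambda$ is an eigenvalue}.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $\vartheta=\theta-\varphi$, with $\varphi,\beta$ as in
Lemma~\ref{lem-phase}. By \eqref{miura},
\[
  w=\cos\vartheta+\mathcal O(|\beta|),\qquad
  a=-(\lambda+\sin\vartheta)+\mathcal O(|\beta|),\qquad
  \vartheta_x=2a-\varphi_x .
\]
The bounded function $N(\vartheta)=-\cos\vartheta/(1+\lambda\sin\vartheta)$
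has derivative $(\lambda+\sin\vartheta)/(1+\lambda\sin\vartheta)^2$. Hence
\[
  \partial_xN(\vartheta)\,\le\,-c(\lambda+\sin\vartheta)^2
  +C(|\beta|^2+\varphi_x^2),
\]
so that $\lambda+\sin\vartheta$, $a$ and $\vartheta_x$ are bounded in
$L^2$, uniformly in time. In particular $\lambda+\sin\vartheta\to0$ as
$|x|\to\infty$, and $\cos\vartheta$ has a constant sign near each end. As
$\bigl||\cos\vartheta|-\kappa\bigr|\le C|\lambda+\sin\vartheta|$, this
proves a).

By a), $\log r(x,0)=\pm\kappa x+\mathcal O(1+|x|^{1/2})$ on each half-line,
with a sign determined by the square integrability of $\psi$ there. This
is \eqref{growth} for $t=0$. Next, \eqref{system} gives
$(\partial_t-2\lambda\partial_x)\log r=-a_x-2aw$, and $|w|\le1+|\beta|$. For
$\ell\ge1$, the time derivative of
$\int\varrho_\ell(y-x_0+2\lambda t)\log r(y,t)\dd y$ is therefore
$\mathcal O(\ell^{-1/2})$. This average differs from
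$\log r(x_0-2\lambda t,t)$ by $\mathcal O(\ell)$. Choosing
$\ell=(1+|t|)^{2/3}$, we obtain
\[
  |\log r(x,t)-\log r(x+2\lambda t,0)|\,\le\,C(1+|t|)^{2/3},
\]
and b) follows.
\end{proof}

Now let $\psi$ be a real eigenfunction. By \eqref{continuity}, we can
normalize it so that $\int r^2\dd x=1$ for all $t$. Then
\begin{equation}\label{rbound}
  C^{-1}\,\le\,\|r(t)\|_{L^\infty}\,\le\,C,\qquad t\in\R .
\end{equation}
Indeed, $\|r\|_{L^\infty}^2\le\int|w|r^2\le1+\|\beta\|_{L^2}\|r\|_{L^\infty}$.
The eigenvalue equation for $L_1+\mathcal V$ gives the lower bound, since
it implies
$(1-|\lambda|)\|\psi\|_{L^2}\le\|\mathcal V\|_{L^2}\|\psi\|_{L^\infty}$.

We define the modulation parameters $\xi(t)$, $\alpha(t)$ attached to
$\lambda$ by
\begin{equation}\label{moddef}
  \int_\R\tanh(x-\xi)\,r^2\dd x\,=\,0,\qquad
  \alpha\,=\,\pi+\int_\R\varrho(x-\xi)\,\theta\dd x .
\end{equation}
The first integral has a negative derivative in $\xi$ and limits $\mp1$
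at $\pm\infty$. By \eqref{system}, \eqref{continuity} and the implicit
function theorem, $\xi$ and $\alpha$ are well defined and of class $C^1$,
with
\begin{equation}\label{moddot}
\begin{split}
  \dot\xi\,&=\,-2\lambda+2\,\frac{\int\sech^2(x-\xi)\,ar^2\dd x}
  {\int\sech^2(x-\xi)\,r^2\dd x}\,,\\
  \dot\alpha\,&=\,2\bigl\langle w_x-w^2+\kappa^2+(\dot\xi-2\lambda)a-3a^2,\
  \varrho(\cdot-\xi)\bigr\rangle .
\end{split}
\end{equation}

\section{Proof of orbital stability of the black and dark solitons}
\label{sec:stability}

We fix $s\ge0$ and $\mu\in(-1,1)$. Constants depend only on $s$ and $\mu$,
the parameter $\lambda$ is close to $\mu$, and $\epsilon$ is small. We use
the product rules $H^s\cdot H^s\subset H^{s-1}$ and
$H^{s+1}\cdot H^s\subset H^s$. We also use that multiplication by
$e^{\pm i\theta}$ is bounded on $H^{s-1}$ and $H^s$ when
$\|\theta_x\|_{H^s}\le1$. Let $P_\lambda=W+i\lambda=-Q_\lambda$, and note
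that $d_s(Q_\lambda,Q_\mu)\le C|\lambda-\mu|$.

\begin{lemma}\label{lem-chart}
{\bf a)} If $q$ is given by \eqref{miura} and
\begin{equation}\label{small}
  |\lambda-\mu|+\|a\|_{H^s}+\|w-W\|_{H^s}\,\le\,\epsilon,
\end{equation}
then $d_s(-e^{-i\theta(0)}q,Q_\mu)\le C\epsilon$.\\[1mm]
{\bf b)} If $d_s(q,Q_\mu)\le\epsilon$, then $L_q$ has exactly one eigenvalue
$\lambda$ in a fixed neighborhood of $\mu$, and its eigenfunction
satisfies \eqref{small} with $C\epsilon$ in place of $\epsilon$.
\end{lemma}

\begin{proof}
For a), we may assume $\theta(0)=0$, so that
$|\theta(x)|\le C\epsilon|x|^{1/2}$. With $y=w-W+ia$, we have
\[
  q_x-P_\lambda'=(e^{i\theta}-1)W_x+e^{i\theta}\bigl(y_x+2ia(P_\lambda+y)\bigr),
  \qquad|q|^2-|P_\lambda|^2=2\Re(\bar P_\lambda y)+|y|^2 .
\]
The claim follows from the product rules and the exponential decay of
$W_x$. We prove b) in two steps.

\smallskip\noindent{\bf Step 1:} We show that, for every $\lambda$ near
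$\mu$,
\begin{equation}\label{gauge}
  q=e^{i\varphi}(P_\lambda+\beta),\qquad
  \|\varphi_x\|_{H^s}+\|\beta\|_{H^s}\le C\epsilon',\qquad
  \epsilon':=\epsilon+|\lambda-\mu| .
\end{equation}
Let $Q=Q_\lambda$ and $p=Q+\varrho*(q-Q)$. Then $p$ is bounded,
$|p-Q|\le C\epsilon'(1+|x|)^{1/2}$, and
$\|q-p\|_{H^s}+\|p_x-Q_x\|_{H^k}\le C_k\epsilon'$ for all $k$. By
\eqref{modulus}, $|p|^2-|Q|^2$ is $\mathcal O(\epsilon')$ in $H^{-1}$. Its
derivative $2\Re\bigl((\bar p-\bar Q)Q_x+\bar p(p_x-Q_x)\bigr)$ is
$\mathcal O(\epsilon')$ in every $H^k$, hence so is the function itself.
For $|x|\ge1$ we can thus write $p=Q\,(1+\rho)e^{i\varphi_1}$, with real
functions $\rho,\varphi_1$ and $\varphi_1(\pm1)=\mathcal O(\epsilon')$. Both
$\rho$ and
\[
  \partial_x\varphi_1\,=\,\Im\Bigl(\frac{p_x-Q_x}{p}-\frac{Q_x(p-Q)}{pQ}\Bigr)
\]
are $\mathcal O(\epsilon')$ in $H^k(|x|>1)$. We obtain \eqref{gauge} with
$\varphi=\pi+\chi\varphi_1$, where $\chi$ is smooth, vanishes on $[-1,1]$
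and equals $1$ for $|x|\ge2$.

\smallskip\noindent{\bf Step 2:} By \eqref{gauge} with $\lambda=\mu$, the
operator $L_q$ is unitarily equivalent to $L_{P_\mu}$ plus a potential of
size $\mathcal O(\epsilon)$ in $L^2$. The simple isolated eigenvalue $\mu$
thus gives rise to a unique nearby eigenvalue
$\lambda=\mu+\mathcal O(\epsilon)$. We use \eqref{gauge} with this
$\lambda$. The angles $\theta=\varphi+\vartheta$ of the real solutions are
characterized by
\begin{equation}\label{vartheta}
  \vartheta_x+2W\vartheta\,=\,2W(\vartheta-\sin\vartheta)
  +2\lambda(\cos\vartheta-1)+2\Im(\beta e^{-i\vartheta})-\varphi_x .
\end{equation}
The operator $\partial_x+2W:H^1(\R_\pm)\to L^2(\R_\pm)$ is invertible. For
instance, on $\R_+$ its inverse has the kernel
$-\cosh^2(\kappa x)/\cosh^2(\kappa y)$, $y>x$. By the contraction principle,
\eqref{vartheta} has solutions $\vartheta_\pm$ of size
$\mathcal O(\epsilon)$ in $H^1(\R_\pm)$. For these solutions
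$w-W\in L^2(\R_\pm)$, so they correspond to $\psi_\pm$. As $\lambda$ is an
eigenvalue, $\vartheta_+(0)=\vartheta_-(0)$ modulo $2\pi$, and smallness
forces equality. So the eigenfunction satisfies
$\|\vartheta\|_{H^1(\R)}\le C\epsilon$, and repeated use of
\eqref{vartheta} gives $\|\vartheta\|_{H^{s+1}}\le C\epsilon$. We conclude
using $w+i(\lambda+a)=(P_\lambda+\beta)e^{-i\vartheta}$.
\end{proof}

In the variables \eqref{miura}, the transformation \eqref{darboux} leaves
$\theta$ unchanged and acts on $w$ alone. Indeed, if
\[
  Y=\int_x^\infty r^2\dd y,\qquad m=\frac{r^2}{Y},\qquad b=w+m-\kappa,
  \qquad u=b+ia,
\]
then $\tilde q=e^{i\theta}(\kappa+i\lambda+u)$, and
\begin{equation}\label{meq}
  m_x\,=\,2wm+m^2\,=\,2(\kappa+b)m-m^2 .
\end{equation}
For the soliton, $b=0$ and $m=m_0:=\kappa-W$.

\begin{lemma}\label{lem-darboux}
If $\|w-W\|_{H^s}\le\epsilon$, then $\|b\|_{H^s}\le C\epsilon$, and there
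exists $\xi'\in\R$ such that $\|w(\cdot+\xi')-W\|_{H^s}\le C\|b\|_{H^s}$.
\end{lemma}

\begin{proof}
A function $m_0+n$ solves the first equation in \eqref{meq} if and only if
\begin{equation}\label{neq}
  n_x-2\kappa n\,=\,2(w-W)(m_0+n)+n^2 .
\end{equation}
By contraction, \eqref{neq} has a solution with
$\|n\|_{H^{s+1}}\le C\epsilon$. For large $x$, the function $r^2/(m_0+n)$
has derivative $-r^2$ and tends to zero, so it equals $Y$. Hence
$m=m_0+n$, and $b=w-W+n$ is $\mathcal O(\epsilon)$ in $H^s$.

As $m$ has limits $0$ and $2\kappa$, there is $\xi'$ with $m(\xi')=\kappa$.
We translate so that $\xi'=0$ and set again $n=m-m_0$. The second equation
in \eqref{meq} gives
\[
  n_x-2Wn\,=\,2b(m_0+n)-n^2,\qquad n(0)=0 .
\]
The operator $\partial_x+2\kappa\tanh(\kappa x)$ maps $H^{s+1}$ onto $H^s$,
and its kernel is spanned by $\sech^2(\kappa x)$. This follows from
Duhamel's formula, as in \cite[Section~2]{GP}. By contraction, the problem
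above has a solution with $\|n\|_{H^{s+1}}\le C\|b\|_{H^s}$. By uniqueness
for ordinary differential equations, this solution is $m-m_0$. Finally
$w-W=b-n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-main}]
All terms in \eqref{coercive} are invariant under translations and phase
rotations. So Lemmas~\ref{lem-chart}\,b) and \ref{lem-darboux} give
$|\lambda-\mu|+\|u\|_{H^s}\le C\DD(q)$. Conversely,
Lemmas~\ref{lem-darboux} and \ref{lem-chart}\,a) give
$\DD(q)\le C(|\lambda-\mu|+\|u\|_{H^s})$. Next, we have
\[
  e^{-i\theta}\tilde q_x=u_x+2ia(\kappa+i\lambda+u),\qquad
  |\tilde q|^2-1=2\kappa b+2\lambda a+|u|^2,
\]
so that $E^s(\tilde q)\le C\|u\|_{H^s}$. The sum of these two expressions is
$u_x+2\kappa u+u^2$. Therefore
$\|u\|_{H^s}\le CE^s(\tilde q)+C\|u\|_{H^s}^2$, and the last term can be
absorbed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-orbital}]
We first note that $|\DD(p)-\DD(q)|\le C_q\|p-q\|_{H^s}$ if
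$\|p-q\|_{H^s}\le1$. Assume that the solution $q$ is smooth, and let $J$ be
the largest open interval containing $0$ on which $\DD(q(t))<\epsilon_0$.
The eigenvalue $\lambda$ near $\mu$ does not depend on time.

We claim that $\tilde q$ solves \eqref{nls}. By \eqref{continuity},
$Y_t+2(a-\lambda)Y_x=0$, and $1/Y$ solves the same equation. So
$\tilde r=r/Y$, whose square is $\partial_x(1/Y)$, satisfies
\eqref{continuity}. Moreover $\tilde w=\tilde r_x/\tilde r=w+m$, and
$\tilde w_x-\tilde w^2=w_x-w^2$ by \eqref{meq}. Thus $(\tilde r,\theta)$
solves \eqref{system}, which proves the claim. Differentiating
\eqref{miura} and \eqref{neq} repeatedly, we see that $u$ is bounded in
every $H^k$ for $t\in J$. Hence $\tilde q$ is bounded, and $\tilde q_t$ is
bounded in $L^2$. By Gronwall's lemma for the $L^2$ norm of the
difference, $\tilde q$ coincides on $J$ with the solution given by
Theorem~\ref{thm-KL}. Now \eqref{coercive} and \eqref{apriori} yield
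\[
  \DD(q(t))\,\le\,C\bigl(|\lambda-\mu|+E^s(\tilde q(t))\bigr)
  \,\le\,C\bigl(|\lambda-\mu|+E^s(\tilde q(0))\bigr)\,\le\,C\delta,
  \qquad t\in J .
\]
If $\delta_0$ is small, it follows that $J=\R$. By approximation, the bound
$\DD(q(t))\le C\delta$ extends to all data in $X^s$.

It remains to check that the parameters \eqref{moddef} can be used. By
Lemma~\ref{lem-chart}\,b), for each $t$ there is $\xi'$ such that
$\|a\|_{H^s}+\|w(\cdot+\xi')-W\|_{H^s}\le C\delta$. Then
\[
  r(x+\xi')\,=\,r(\xi')\sech(\kappa x)\exp\bigl(\mathcal O(\delta|x|^{1/2})\bigr),
\]
and \eqref{moddef} gives $|\xi-\xi'|+|\alpha-\pi-\theta(\xi)|\le C\delta$.
We may thus replace $\xi'$ by $\xi$. The estimate \eqref{orbital} follows
from Lemma~\ref{lem-chart}\,a) and \eqref{moddot}, because
$W_x-W^2+\kappa^2=0$.
\end{proof}

\section{The reflectionless property of limit profiles}
\label{sec:reflectionless}

We say that $q\in X^0$ is \emph{reflectionless} if $f_-=\overline{f_+}$
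almost everywhere on $\Sigma$. This means that $(1,f_-)$ is proportional to
$(f_+,1)^\dagger$, so the condition does not depend on the point $x$. We
use standard facts on Hardy spaces and outer functions, see \cite{Du}. The
Hardy spaces $\mathsf H^p$ of $\C_+$ are transplanted from the disc, so that
the measure on $\R$ is $\dd\lambda/(1+\lambda^2)$.

The first step is a local Szeg\H{o} condition.

\begin{lemma}\label{lem-szego}
If $q\in X^0$, then $\log(1-|f_\pm(\cdot\,;0)|^2)$ is locally integrable in
the interior of $\Sigma$.
\end{lemma}

\begin{proof}
The symmetry $q(x)\mapsto-\bar q(-x)$ exchanges $f_+$ and $f_-$, so we
consider $f_+$. Let $I=[\lambda',\lambda'']$ lie in the interior of
$\Sigma$, and let $B_+$ be the upper half-disc with diameter $I$. We set
$z=\sqrt{\lambda^2-1}$, with $\Im z>0$ in $\C_+$, and
\[
  g_0=-i(\lambda-z),\qquad g_1=-i(\lambda+z),\qquad\hbox{so that}\quad
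  g_0g_1=-1,\quad g_0-g_1=2iz .
\]
On the closure of $B_+$ we have $z\ne0$, $|g_0|<1<|g_1|$ and
$\Im z\ge c\Im\lambda$.

Write $q=e^{i\varphi}(1+\beta)$, and replace $q$ by the constant
$e^{i\varphi(N)}$ on $(N,\infty)$. Let $\psi$ and $f_N$ be the functions
$\psi_+$ and $f_+$ of this potential. They extend analytically across $I$,
where $|f_N|<1$. On $[0,N]$, the function $g=e^{-i\varphi}f_N$ satisfies
$|g|<1$ and
\begin{equation}\label{geq}
  g_x=-(g-g_0)(g-g_1)+\mathcal R(g),\qquad g(N)=g_0,\qquad
  \mathcal R(g)=\beta-i\varphi_xg-\bar\beta g^2 .
\end{equation}
So $y=(g-g_0)/(g-g_1)$ solves $y_x=-2izy+2iz\mathcal R(g)/(g-g_1)^2$ with
$y(N)=0$. Young's inequality gives
$\|g-g_0\|_{L^2(0,N)}\le C/\Im\lambda$ in $B_+$, uniformly in $N$.

By \eqref{ZS}, $\partial_x\log\psi_2=iz+(g-g_0)+\bar\beta g$. On the other
hand, \eqref{geq} can be written as
$2iz(g-g_0)=\mathcal R(g)-g_x-(g-g_0)^2$. Combining these relations, we
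find
\[
  \partial_x\log\psi_2\,=\,\Lambda-\frac{g_x}{2iz}
  +\mathcal O\bigl(|g-g_0|(|g-g_0|+|\beta|+|\varphi_x|)\bigr),\qquad
  \Lambda=iz+\frac{2\Re\beta-(\lambda-z)\varphi_x}{2iz}\,.
\]
The function $Z_N(\lambda)=\int_0^N(\Lambda-\partial_x\log\psi_2)\dd x$ is
analytic near the closure of $B_+$, and $|Z_N|\le C(\Im\lambda)^{-2}$ in
$B_+$. For $\lambda\in I$, the term $\Lambda$ is purely imaginary and
$|\psi_2|^2(1-|g|^2)$ does not depend on $x$. Hence
\[
  2\Re Z_N\,=\,\log(1-|g_0|^2)-\log(1-|f_N(\lambda;0)|^2),\qquad\lambda\in I .
\]
Let $\varpi=(\lambda-\lambda')^2(\lambda-\lambda'')^2$. Then $\varpi Z_N$ is
bounded on the semicircle, uniformly in $N$, and Cauchy's theorem gives
\[
  -\int_I\varpi\log(1-|f_N(\lambda;0)|^2)\dd\lambda\,\le\,C .
\]
As $N\to\infty$, $f_N\to f_+$ in $\C_+$, hence weakly in $L^2(I)$. The
function $-\log(1-|\zeta|^2)$ is convex and nonnegative on the unit disc,
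so the bound passes to the limit.
\end{proof}

We come to the central argument. The two Weyl solutions are related on
$\Sigma$ by a linear identity whose coefficients do not depend on $(x,t)$.
After a suitable normalization, one term in this identity carries a rapidly
oscillating analytic factor, and it disappears in the weak limit.

\begin{proposition}\label{prop-reflectionless}
Let $q_0\in X^0$, $t_n\to+\infty$ and $x_n\in\R$. If
$q(\cdot+x_n,t_n)\to q_*$ in $L^2_\loc$, then $q_*$ is reflectionless.
\end{proposition}

\begin{proof}
We pass to subsequences freely. Let $f_\pm$, $f_\pm^n$ be the Weyl
functions of $q$ at the points $(0,0)$, $(x_n,t_n)$, and let $f_\pm^*$ be
those of $q_*$ at $x=0$. Then $f^n_\pm\to f^*_\pm$ in $\C_+$. With
$T_n=T(\lambda;x_n,t_n)$, we define $\gamma_n,\delta_n$ by
\[
  \psi^n_+:=T_n\begin{pmatrix}f_+\\1\end{pmatrix}
  =\gamma_n\begin{pmatrix}f_+^n\\1\end{pmatrix},\qquad
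  \psi^n_-:=T_n\begin{pmatrix}1\\f_-\end{pmatrix}
  =\delta_n\begin{pmatrix}1\\f_-^n\end{pmatrix}.
\]
These functions are analytic in $\C_+$. Let $D=1-f_+f_-$ and
$D_n=1-f_+^nf_-^n$. The properties of $T_n$ give
\begin{equation}\label{invariants}
  \gamma_n\delta_nD_n=D,\qquad|\gamma_n|^2(1-|f_+^n|^2)=1-|f_+|^2,\qquad
  |\delta_n|^2(1-|f_-^n|^2)=1-|f_-|^2,
\end{equation}
where the first identity holds in $\C_+$ and all three hold almost
everywhere on $\R$.

\smallskip\noindent{\bf Step 1: Exponential growth.} Let
$\ell_n=|x_n|+t_n$. By \eqref{Tbound} for $T_n^{\pm1}$, the harmonic
functions $h_n=\ell_n^{-1}\log|\gamma_n|$ are uniformly bounded on bounded
subsets of $\C_+$. We may assume that $h_n\to h$ in $\C_+$ and that
$(x_n,t_n)/\ell_n\to(x_*,t_*)\ne(0,0)$. If $\lambda\in(-1,1)$ is not an
eigenvalue, \eqref{growth} shows that
$h_n(\lambda)\to-\kappa(x_*+2\lambda t_*)$. By the Poisson formula in the
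unit half-disc, these are the boundary values of $h$ on $(-1,1)$. So
$h\not\equiv0$.

\smallskip\noindent{\bf Step 2: Normalization.} Fix a compact interval $I$
in the interior of $\Sigma$, and let $\sigma=(1-|f_+|^2)(1-|f_-|^2)$. By
Lemma~\ref{lem-szego}, $\log\sigma\in L^1(I)$. The functions $D_n$ have
positive real part, hence are outer, and $1/D_n(i)$ is bounded. So $1/D_n$
is bounded in $\mathsf H^{3/4}$ by Kolmogorov's theorem. Likewise
$G_n=2/D_n-1$ has positive real part, and $\Re G_n$ is bounded in $L^1(I)$.
Since $\Re G_n\ge(1-|f_\pm^n|^2)/|D_n|^2$ and $|D|\le2$, we deduce from
\eqref{invariants} that
\begin{equation}\label{L2bound}
  \sigma\,\le\,|\gamma_n|^2,\ |\delta_n|^2\,\le\,4\sigma^{-1}\Re G_n
  \qquad\hbox{a.e. on }I .
\end{equation}
Let $\Gamma_n$ be an outer function with modulus $|\gamma_n|$ on $I$ and
$|D_n|^{-1/2}$ on $\R\setminus I$. Then $\Delta_n=D/(\Gamma_nD_n)$ is outer,
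with modulus $|\delta_n|$ on $I$ and $|D||D_n|^{-1/2}$ elsewhere. Let $O$ be
an outer function with modulus $\sigma^{1/2}$ on $I$ and $1$ elsewhere. By
\eqref{L2bound}, $O\Gamma_n$ and $O\Delta_n$ are bounded in
$\mathsf H^{3/2}$. We may assume that they converge weakly, hence pointwise
in $\C_+$, to some functions $\Gamma$ and $\Delta$. As
$\Gamma\Delta(1-f_+^*f_-^*)=O^2D$, neither limit vanishes identically.

Define an analytic function $\Phi_n$ in $\C_+$ by
$\gamma_n=\Gamma_ne^{i\Phi_n}$. Then $\delta_n=\Delta_ne^{-i\Phi_n}$, and
$\Psi^n_\pm:=Oe^{\mp i\Phi_n}\psi^n_\pm$ satisfy
\begin{equation}\label{weak}
  \Psi^n_+\rightharpoonup\Gamma\begin{pmatrix}f_+^*\\1\end{pmatrix},\qquad
  \Psi^n_-\rightharpoonup\Delta\begin{pmatrix}1\\f_-^*\end{pmatrix}
  \qquad\hbox{in }\mathsf H^{3/2}.
\end{equation}

\smallskip\noindent{\bf Step 3: The phase.} Let $B$ be a disc whose closed
diameter lies in the interior of $I$, and let $B_+=B\cap\C_+$. By
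\eqref{L2bound}, the boundary values of $\log|\Gamma_n|$ are bounded in
$L^1(\dd\lambda/(1+\lambda^2))$. By Step~1 they are $\mathcal O(\ell_n)$
uniformly on $I$. So $\ell_n^{-1}\log|\Gamma_n|$ is uniformly bounded in
$B_+$ and tends to zero there. It follows that
\[
  \ell_n^{-1}\Im\Phi_n\,=\,\ell_n^{-1}\log|\Gamma_n|-h_n
\]
is uniformly bounded in $B_+$ and converges to $-h$. Its boundary values
vanish almost everywhere on the diameter, so it extends to $B$ by odd
reflection. The extensions converge locally uniformly in $B$, together with
their derivatives. Their limit is odd, harmonic and not identically zero,
so its normal derivative on $B\cap\R$ has only isolated zeros. Every other
point of $B\cap\R$ is thus the center of a disc $B'\subset B$ such that,
for large $n$ and for one choice of the sign,
\begin{equation}\label{sign}
  \pm\Im\Phi_n(\lambda)\,\ge\,c\,\ell_n\Im\lambda,\qquad\lambda\in B'_+ .
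\end{equation}

\smallskip\noindent{\bf Step 4: The limit.} Suppose that the sign in
\eqref{sign} is $+$, and let $J=B'\cap\R$. Since $|f_+|<1$ almost
everywhere on $J$, we can write
$(1,f_-)=A_1(f_+,1)^\dagger+A_2(f_+,1)$, where $A_1,A_2$ are finite almost
everywhere and do not depend on $n$. We apply $T_n$, which commutes with
$\dagger$, and multiply by $Oe^{i\Phi_n}$. As $\Phi_n$ is real on $J$, this
gives
\begin{equation}\label{relation}
  \Psi_-^n\,=\,A_1\,(O/\bar O)\,(\Psi_+^n)^\dagger+A_2\,e^{2i\Phi_n}\Psi_+^n
  \qquad\hbox{a.e. on }J .
\end{equation}
The sequence $e^{2i\Phi_n}\Psi^n_+$ is bounded in $L^{3/2}(J)$, and it tends
weakly to zero. Indeed, by Cauchy's theorem, its integral against a
polynomial equals an integral over the semicircle. There the integrand is
bounded by $C(\Im\lambda)^{-2/3}e^{-2c\ell_n\Im\lambda}$, and dominated
convergence applies. We now use \eqref{weak} to pass to the weak limit in
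\eqref{relation}, on each subset of $J$ where $A_1$ and $A_2$ are bounded.
We obtain
\[
  \Delta\begin{pmatrix}1\\f_-^*\end{pmatrix}\,=\,A_1\,(O/\bar O)\,\bar\Gamma
  \begin{pmatrix}1\\\overline{f_+^*}\end{pmatrix}\qquad\hbox{a.e. on }J .
\]
As $\Delta\ne0$ almost everywhere, $f_-^*=\overline{f_+^*}$ almost
everywhere on $J$. If the sign in \eqref{sign} is $-$, we express $(f_+,1)$
in terms of $(1,f_-)^\dagger$ and $(1,f_-)$ instead. The oscillating term
is then $e^{-2i\Phi_n}\Psi_-^n$, and the conclusion is the same. Since $I$
and $B$ are arbitrary, the proof is complete.
\end{proof}

The classification of reflectionless potentials is classical under decay
assumptions. We include a short proof of the case that we need.

\begin{lemma}\label{lem-classify}
Let $q\in X^0$ be reflectionless. If $L_q$ has no eigenvalue, then $q$ is a
unimodular constant. If $\lambda_0$ is its only eigenvalue, then
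$q=\omega Q_{\lambda_0}(\cdot-x_0)$ for some $x_0\in\R$ and $|\omega|=1$.
\end{lemma}

\begin{proof}
The map $\lambda(\zeta)=(\zeta+\zeta^{-1})/2$ sends the lower half of the
unit disc onto $\C_+$. For fixed $x$, we set $F(\zeta)=f_+(\lambda(\zeta))$
if $\Im\zeta<0$, and $F(\zeta)=\overline{f_-(\lambda(\bar\zeta))}$ if
$\Im\zeta>0$. Both functions are bounded and their boundary values agree
almost everywhere on $(-1,1)$, so $F$ is analytic in the disc. It is an
inner function, analytic on the unit circle except possibly at $\pm1$.

The eigenvalues are the numbers $\cos\phi$, $0<\phi<\pi$, such that
$F(e^{i\phi})=F(e^{-i\phi})$. The argument of $F(e^{i\phi})/F(e^{-i\phi})$
increases with $\phi$. Its total increase is $2\pi d$ if $F$ is a Blaschke
product of finite degree $d$. It is infinite if $F$ has infinitely many
zeros or a singular factor. Thus $F$ is a Blaschke product of degree $1$ in
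the first case of the lemma, and of degree $2$ in the second.

The Taylor coefficients of $F=\sum F_k(x)\zeta^k$ are continuous in $x$, by
Vitali's theorem. By analytic continuation of the integrated form of
\eqref{riccati}, we have $F_x=q-i(\zeta+\zeta^{-1})F-\bar qF^2$ for
$0<|\zeta|<1$. Comparing coefficients, we find that $q$ is smooth and that
\[
  F_0=0,\qquad F_1=-iq,\qquad F_2=q_x,\qquad F_3=i(q_{xx}+\eta q),\qquad
  \eta:=1-|q|^2 .
\]
If the degree is $1$, then $|q|=1$ and $q_x=0$. If it is $2$, then $\eta>0$
and $F=\zeta(F_1+\omega\zeta)/(1+\bar F_1\omega\zeta)$ with $|\omega(x)|=1$.
Expanding in $\zeta$ gives
\[
  q_x=\omega\eta,\qquad q_{xx}+\eta q=-\bar q\,\omega^2\eta .
\]
Differentiating the first relation and using the second, we get
$\omega_x=0$. So $\bar\omega q=y-i\mu$, where $\mu$ is a real constant and
$y$ is a real function with $y_x=1-\mu^2-y^2>0$. Hence
$q=\omega Q_\mu(\cdot-x_0)$. As $\mu$ is an eigenvalue of this potential,
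$\mu=\lambda_0$.
\end{proof}

\section{Proof of soliton resolution}
\label{sec:resolution}

For each eigenvalue $\lambda_j$, let $r_j,\theta_j,a_j,w_j$ correspond to
the normalized real eigenfunction, and define $\xi_j,\alpha_j$ by
\eqref{moddef}.

\begin{proof}[Proof of Theorem~\ref{thm-resolution}]
Let $t_n\to+\infty$ and $x_n\in\R$. By Lemma~\ref{lem-compact}, we may
assume that $q(\cdot+x_n,t_n)\to q_*$ in $H^s_\loc$. The associated
functions $G$ converge in $\C_+$, so their representing measures converge
vaguely. By \eqref{measure}, every eigenvalue of $L_{q_*}$ is one of the
$\lambda_j$. Moreover, $\lambda_j$ is an eigenvalue of $L_{q_*}$ if and only
if $r_j(x_n,t_n)$ has a positive limit. In that case \eqref{growth} gives
$|x_n+2\lambda_jt_n|=o(|x_n|+t_n)$, that is, $x_n/t_n\to-2\lambda_j$. This
can happen for at most one $j$. By Proposition~\ref{prop-reflectionless} and
Lemma~\ref{lem-classify}, either $q_*$ is a unimodular constant, or
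$q_*=\omega Q_{\lambda_j}(\cdot-x_0)$.

In the second case, \eqref{measure} at the point $x_n+x$ shows that
\begin{equation}\label{rlimit}
  r_j(x_n+x,t_n)^2\,\to\,\frac{\kappa_j}{2}\sech^2\bigl(\kappa_j(x-x_0)\bigr),
  \qquad x\in\R .
\end{equation}
Both sides have integral one, so the convergence holds in $L^1(\R)$. By
\eqref{moddef}, $\xi_j(t_n)-x_n\to x_0$. This is excluded under the
assumption of b), which is therefore proved.

To prove a), fix $j$ and a sequence $t_n\to+\infty$. By \eqref{rbound}, we
can choose $x_n$ such that $r_j(x_n,t_n)\ge c>0$. Along a subsequence, we
are then in the second case, with this value of $j$. Since
$\xi_j(t_n)-x_n$ converges, we may replace $x_n$ by $\xi_j(t_n)$, and then
$x_0=0$. After a further extraction, the translated eigenfunctions converge
locally uniformly to a real solution of \eqref{ZS} for $q_*$. By
\eqref{rlimit}, it is an eigenfunction. So, in the frame centered at
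$\xi_j(t_n)$, we have $\theta_j-\alpha_j+\pi\to0$ locally uniformly, while
$a_j\to0$ and $w_j\to-\kappa_j\tanh(\kappa_j\,\cdot)$ in $L^2_\loc$. By
\eqref{miura}, $e^{-i\alpha_j}q(\cdot+\xi_j,t_n)\to Q_{\lambda_j}$ in
$L^2_\loc$, hence in $H^s_\loc$ by compactness. Finally, \eqref{moddot},
\eqref{rbound} and Lemma~\ref{lem-real}\,a) give
$\dot\xi_j(t_n)\to-2\lambda_j$ and $\dot\alpha_j(t_n)\to0$. As the sequence
$t_n$ is arbitrary, a) follows.
\end{proof}

For the energy estimate \eqref{cone}, we use a monotonicity argument of the
type introduced by Martel and Merle \cite{MM}, which was adapted to
\eqref{nls} in \cite{BGSc,BGS}. We carry it out in the variables
\eqref{miura}, which allows $q$ to vanish.

\begin{proof}[Proof of Theorem~\ref{thm-energy}]
Any sequence $(x_n,t_n)$ with $t_n\to+\infty$ has a subsequence along which
either $x_n-\xi_j(t_n)$ converges for a single $j$, or
$|x_n-\xi_j(t_n)|\to\infty$ for all $j$. Since convergence in $H^1_\loc$ is
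locally uniform, Theorem~\ref{thm-resolution} gives \eqref{uniform}. We
prove \eqref{cone} in four steps.

\smallskip\noindent{\bf Step 1: Two conservation laws.} Fix
$\lambda\in(-1,1)$ which is not an eigenvalue, and use \eqref{miura} for the
solution $\psi_-$. We now set $b=w-\kappa$ and $v=(a,b)$. By
Lemma~\ref{lem-real}\,a) and \eqref{miura}, $v(t)\in L^2$, and
$\|v\|_{L^\infty}+\|v_x\|_{L^2}$ is bounded uniformly in time. By
\eqref{system}, $v_t=\partial_x\mathcal A$, where
$\mathcal A=Mv-(3a^2+b^2,\,2ab)$ and
\[
  Mv=\mathsf Jv_x+M_0v,\qquad
  \mathsf J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
  M_0=-2\begin{pmatrix}\lambda&\kappa\\\kappa&-\lambda\end{pmatrix}.
\]
With $\mathcal H=\frac12v\cdot Mv-a^3-ab^2$, a direct calculation gives
\begin{align}\label{law1}
  \partial_t|v|^2&\,=\,\partial_x\bigl(2v\cdot\mathsf Jv_x+v\cdot M_0v
  -4a|v|^2\bigr),\\ \nonumber
  \partial_t\mathcal H&\,=\,\tfrac12\partial_x\bigl(|\mathcal A|^2
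  +\mathsf Jv_x\cdot\mathcal A\bigr)+\tfrac12\partial_x^2
  (v\cdot\mathsf J\mathcal A).
\end{align}
These identities extend from smooth solutions to $X^1$ by approximation.
Note that $|Mv|^2=|v_x|^2+4|v|^2+2\mathsf Jv_x\cdot M_0v$, and that the last
term is the derivative of a quadratic form in $v$. Writing
$e=|v|^2+|v_x|^2$, we can thus put the second law in the form
\begin{equation}\label{law2}
  \partial_t\mathcal H=\partial_x\mathcal K+\partial_x^2\mathcal O(e),\qquad
  \mathcal K=\tfrac14|Mv|^2+|v|^2+\tfrac34|v_x|^2+\mathcal O(|v|e).
\end{equation}
Fix $c'\in(c,2)$. Since $|v\cdot Mv|\le\frac14|Mv|^2+|v|^2$, there is
$c_1>0$ such that
\begin{equation}\label{positive}
  \mathcal K+\nu\mathcal H\,\ge\,c_1e\qquad\hbox{if $|\nu|\le c'$ and $|v|$ is
  small enough.}
\end{equation}
By \eqref{law1}, the function $N_R=\int\sech(x/R)|v|^2\dd x$ satisfies
$|\dot N_R|\le C(N_R+1)/R$. Using Gronwall's lemma and letting
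$R\to\infty$, we get $\|v(t)\|_{L^2}\le\|v(0)\|_{L^2}$. So $v$ is bounded in
$H^1$, uniformly in time.

\smallskip\noindent{\bf Step 2: Local limits.} Suppose that
$q(\cdot+x_n,t_n)\to q_*$ in $H^1_\loc$. Along a subsequence, the angles
$\theta$ converge locally uniformly modulo $2\pi$, so
$v(\cdot+x_n,t_n)\to v_*$ in $H^1_\loc$. As $v_*\in H^1(\R)$, the limit is
the pair attached to the solution $\psi_-$ of $q_*$. This pair vanishes if
$q_*$ is constant, and we denote it by $v_j$ if $q_*=\omega Q_{\lambda_j}$.
Since $v_j(x+2\lambda_jt)$ satisfies \eqref{law2}, we have
\begin{equation}\label{zero}
  \int_\R\bigl(\mathcal K(v_j)-2\lambda_j\mathcal H(v_j)\bigr)\dd x\,=\,0 .
\end{equation}
Let $\mathcal J$ be the finite set of indices with $2|\lambda_j|\le c'$. By
Theorem~\ref{thm-resolution}, we can choose $R(t)\to\infty$, with
$R(t)=o(t)$, such that $v(\cdot+\xi_j(t),t)-v_j\to0$ in
$H^1(-R(t)-1,R(t)+1)$ for $j\in\mathcal J$. By the same theorem, $v\to0$
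uniformly on
\[
  \Omega(t)\,=\,\{|x|\le c't:\ |x-\xi_j(t)|\ge R(t)\hbox{ for }j\in\mathcal J\}.
\]

\smallskip\noindent{\bf Step 3: Monotonicity.} Let
$\chi\in C_c^\infty(-c',c')$ be nonnegative, and let $\Xi'=\chi$. The
function $\mathcal I(t)=\int\Xi(x/t)\mathcal H\dd x$ is bounded, and
\[
  \dot{\mathcal I}(t)\,=\,-\frac1t\int_\R\chi(x/t)\Bigl(\mathcal K+\frac xt
  \mathcal H\Bigr)\dd x+\mathcal O(t^{-2}).
\]
If $\chi$ vanishes near all the speeds $-2\lambda_j$, then \eqref{positive}
applies on the whole support of $\chi(x/t)$ for large $t$. Therefore
\begin{equation}\label{integrable}
  \int_1^\infty\frac1t\int_\R\chi(x/t)\,e\dd x\dd t\,<\,\infty .
\end{equation}
For general $\chi$, the windows around the solitons contribute $o(1)$ to
$t\dot{\mathcal I}$, by \eqref{zero}. Hence
$-t\dot{\mathcal I}\ge c_1\int_{\Omega(t)}\chi(x/t)e\dd x-o(1)$. As
$\mathcal I$ is bounded, we infer that
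\begin{equation}\label{liminf}
  \liminf_{t\to+\infty}\int_{\Omega(t)}\chi(x/t)|v|^2\dd x\,=\,0 .
\end{equation}
We now choose $\chi$ equal to $1$ near $[-c,c]$, and such that $\chi'$
vanishes near all the speeds $-2\lambda_j$. By \eqref{law1}, and by
\eqref{integrable} for a cut-off that dominates $|\chi'|$, the derivative of
\[
  \int_\R\chi(x/t)|v|^2\dd x\,=\,\sum_{j\in\mathcal J}\chi(-2\lambda_j)
  \|v_j\|_{L^2}^2+\int_{\Omega(t)}\chi(x/t)|v|^2\dd x+o(1)
\]
is integrable at infinity. So this quantity converges, and the lower limit
in \eqref{liminf} is a limit.

\smallskip\noindent{\bf Step 4: Conclusion.} Let $\zeta_t$ be uniformly
Lipschitz cut-off functions, supported in $\Omega(t)\cap\{\chi(x/t)=1\}$ and
equal to $1$ on $\Omega_{c,R(t)+1}(t)$. By \eqref{miura},
\[
  \bigl||q|^2-1\bigr|\le C|v|,\qquad
  q_x=\partial_x\bigl(e^{i\theta}(b+ia)\bigr)+2ia(\kappa+i\lambda)e^{i\theta}.
\]
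Step~3 then shows that $\zeta_t(|q|^2-1)\to0$ in $L^2$ and that
$\zeta_tq_x\to0$ in $H^{-1}$. By \eqref{tight}, the functions $q_x(t)$ are
equicontinuous under translations in $L^2$, and so are the functions
$\zeta_tq_x(t)$. Hence $\zeta_tq_x\to0$ in $L^2$. It remains to consider
the sets $R\le|x-\xi_j(t)|\le R(t)+1$, for $j\in\mathcal J$. By Step~2, the
energy that they contain is at most $C\|v_j\|_{H^1(|x|\ge R)}^2+o(1)$. This
proves \eqref{cone}.
\end{proof}

\begin{remark}
The proofs of Theorems~\ref{thm-resolution} and \ref{thm-energy} use
compactness and give no rate of convergence. We do not claim that
$\xi_j(t)+2\lambda_jt$ or $\alpha_j(t)$ has a limit. In the region
$|x|\ge(2-o(1))t$ we show that the radiation vanishes in the uniformly
local topology, but we do not describe its profile.
\end{remark}

\end{document}
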